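# Monotone Parametric Minimum Cut with Real Capacities: Almost-Linear Time per Slope Scale

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a randomized algorithm that computes all breakpoints of a source-sink-monotone parametric minimum cut problem with affine real capacities in $(\kappa+1)\,m^{1+o(1)}$ arithmetic operations. Here $m$ is the number of edges and $\kappa$ is the number of binary orders of magnitude among the slopes. The bound does not depend on the intercepts or on the constant capacities. It is almost linear whenever the nonzero slopes lie within a polynomial ratio of each other, as in densest subgraph and total variation denoising. For real data, no polynomial improvement over the $\tilde O(nm)$ algorithm of Gallo, Grigoriadis and Tarjan from 1989 was known, even with unit slopes. The algorithm performs small random flow pushes that are correct only in expectation. A single potential pays for them across all numerical scales, while the parameter is determined along the way.

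## 1 Introduction

In the *monotone parametric minimum cut (MPMC) problem*, source capacities grow with a parameter $\lambda$, sink capacities shrink, and all other capacities are fixed. The source side of the minimum cut then only grows. The task is to find, for each vertex, the *breakpoint* at which it changes sides. The guiding question has long been whether this costs more than one static minimum cut.

**State of the Art.** Gallo, Grigoriadis and Tarjan [GGT89] solve the problem in $O(nm\log(n^2/m))$ time. Beines et al. [BKM+24] find the breakpoints in ascending order in $O(n^2m)$ time, with excellent practical performance, and ask for a better bound.

For integer data of magnitude $U$, bisection on $\lambda$ reduces the problem to polylogarithmically many maximum flows in $nU$ [AKM+21], and each of these takes almost-linear time [CKL+22]. This route fails for real data, such as the Euclidean lengths in polygon aggregation. There are two separate obstacles. The static problem has no $O((nm)^{1-\varepsilon})$ strongly polynomial algorithm in the literature [DOSV26]. Moreover, the known reductions from MPMC that do not depend on $U$ may need $n$ static calls in sequence.

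**Our Contribution.** We overcome both obstacles with one algorithm.

**Theorem 1.** *Consider a monotone parametric network with $m$ edges whose capacities are affine functions with real coefficients. Let $a_v\ge0$ be the slope of $c(s,v)-c(v,t)$, and let $\kappa$ be the number of distinct values $\lfloor\log_2a_v\rfloor$ with $a_v>0$. All breakpoints can be computed exactly, with high probability, in time $(\kappa+1)\,m^{1+o(1)}$.*

Time counts arithmetic operations and comparisons. On rational input, all numbers have polynomial length. The case $\kappa=0$ is a static minimum cut with real capacities.

Our subroutine for splitting an instance takes $m^{1+o(1)}$ time for arbitrary slopes. The factor $\kappa$ enters only through the recursion depth. We do not remove it, so for $\kappa=\Theta(n)$ we do not improve on [GGT89].

## 2 Preliminaries

### 2.1 Parametric Capacities

We use the classical closure form of the problem [Pic76]. It consists of a digraph $G=(V,E)$ with vertex weights $b_v(\lambda)=a_v\lambda-w_v$, where $a_v\ge0$. A set is *closed* if no edge leaves it, and *optimal* for $\lambda$ if it is closed and has maximum weight. For a set $B$, write $b_B$ for its total weight and $a(B)$ for its total slope. Let $A=a(V)$.

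To convert a network, give each inner vertex $v$ the weight $c(s,v)-c(v,t)-\sum_{u\ne s,t}c(v,u)$. Replace each inner edge by a new vertex whose weight is its capacity, with edges to both endpoints. Consider a set $S$ of inner vertices together with the edges inside it. Its weight is $\sum_vc(s,v)$ minus the capacity of the cut with source side $S\cup\{s\}$. So optimal sets correspond to minimum cuts.

Let $S^\circ_\lambda$ and $S_\lambda$ be the smallest and the largest optimal set. The optimal weight is convex and piecewise affine in $\lambda$, with left derivative $a(S^\circ_\lambda)$ and right derivative $a(S_\lambda)$. The sets $S_\lambda$ grow with $\lambda$ [GGT89]. The *breakpoint function* is $\beta(v)=\inf\{\lambda:v\in S_\lambda\}\in[-\infty,\infty]$.

### 2.2 Slacks, Flows and Lengths

Add a *ground* vertex $g$ and, for each $v\in V$, edges $(g,v)$ and $(v,g)$. Let $c_e=1$ for the edges into $g$ and $c_e=0$ otherwise. From now on, $m\ge2|V|$ is the number of edges of this extended graph. We assume that it exceeds a suitable constant, adding isolated vertices if necessary.

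For $y\in\mathbb R^V$, with $y_g=0$, the *slack* of $e=(u,v)$ is $s_e(y)=y_v-y_u+c_e$. The polytope $\{y:s(y)\ge0\}$ is the convex hull of the indicator vectors of the closed sets.

A *flow* $x$ may have entries of either sign. It *routes* $d\in\mathbb R^V$ if its net outflow at each $v\ne g$ is $d_v$. In that case,
$$\sum_ex_es_e(y)=\langle c,x\rangle-\langle d,y\rangle.\tag{1}$$
Given lengths $\ell_e>0$, let $\|x\|_\ell=\sum_e\ell_e|x_e|$, and let $\operatorname{dist}$ be the undirected distance. The *transport norm* $\|d\|$ is the minimum of $\|x\|_\ell$ over all flows that route $d$.

### 2.3 Dynamic Data Structures

We use two deterministic data structures. In both, all numbers and the inverse lengths are polynomially bounded, and $\gamma=m^{o(1)}$ is a fixed quantity with $\gamma\ge\log m$. Initialization takes time $m\gamma$.

**Theorem 2 (cycle solver [CKL+24]).** *Let the edges have lengths $\ell_e$ and gradients $\nabla_e$, and fix $q,\Gamma,\eta>0$. A flow can be maintained implicitly under the following operations, in amortized time $\gamma(1+\Gamma/(q\eta))$ each.*

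- *Insert, delete or update an edge, or read its flow.*
- *`ApplyCycle`: either add a circulation $x$ with $\|x\|_\ell=\Gamma$ and $\langle\nabla,x\rangle\le-q\Gamma$, or certify that every circulation $x\ne0$ has $\langle\nabla,x\rangle>-\gamma q\|x\|_\ell$.*

*An edge is reported once its flow has changed by $\eta/\ell_e$ since it was last reported or updated.*

This is the solver restated in [Liu25], where only insertions and updates of reported edges are listed. We also use that the underlying structure is fully dynamic and stores its flow in dynamic trees, so any edge can be read and changed.

**Theorem 3 (vertex sparsifier [KMP24]).** *Let a graph undergo insertions and deletions of edges and of terminals. With worst-case time $\gamma$ per update, one can explicitly maintain a graph $H$ on a subset of the vertices that contains all $k$ terminals and has size at most $\gamma(k+1)$. Distances in $H$ are never smaller than true distances. Between terminals, they are larger by a factor of at most $\gamma$.*

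The usual splitting of vertices removes any degree restriction. We also use that a static minimum-cost flow on $k\le m^{1+o(1)}$ edges, with integers of size $m^{O(1)}$, takes time $k\,m^{o(1)}$ [BCK+23].

## 3 Related Work

### 3.1 Static Max-Flow

The best published strongly polynomial bound is $O(nm)$ [KRT94, Orl13]. Dadush et al. [DOSV26] improve it for structured networks. Karczmarz and Pilarski [KP26] note that there has been no polynomial improvement in general since the 1980s.

Contracting edges with large flow goes back to Tardos [Tar85] and Orlin [Orl93]. Chen et al. [CKL+24] apply it inside an interior point method to maintain strong components. Our descent steps follow their method, and reading vertex potentials off the solver's certificate follows Liu [Liu25]. Our potential is a Bregman divergence, used as in stochastic mirror descent [NY83].

### 3.2 Monotone Parametric Max-Flow

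The dichotomic scheme [ES76] splits an instance where the capacities of two known cuts intersect. Such splits may be arbitrarily unbalanced. The algorithms of [GGT89, Hoc08] compensate by reusing distance labels, and the algorithm of [BKM+24] avoids splitting by sweeping over $\lambda$. We keep the splitting but make it balanced.

### 3.3 Applications

All nonzero slopes are equal in densest subgraph with real edge weights [GGT89] and in total variation denoising with real data [Hoc01]. Theorem 1 solves both exactly in time $m^{1+o(1)}$. In polygon aggregation [RDG+21, BKM+24], the graph is sparse and the slopes are face areas. If these lie within a ratio of $2^{n^{o(1)}}$, the bound drops from $O(n^2\log n)$ to $n^{1+o(1)}$.

## 4 Pivot Search by Random Pushes

Call $\lambda$ a *good pivot* if $a(S_\lambda)\ge\mu A$ and $a(S^\circ_\lambda)\le(1-\mu)A$, where $\mu=m^{-o(1)}$. The algorithm finds a good pivot, splits the instance there and recurses. Its core is the procedure `Probe`. For $A>0$, it produces candidates for a good pivot. For $A=0$, it solves the static problem, and everything below that involves $\lambda$ or slopes is omitted.

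**Parameters.** Let $J=\lceil\sqrt{\log m/\log\gamma}\,\rceil$, $K=\lceil m^{1/J}\rceil$ and $\gamma_0=\lceil40\gamma\ln m\rceil$. Lemmas 10 and 11 supply $\gamma_1,\gamma_2=\gamma^{O(J)}=m^{o(1)}$, which depend only on $m$ and $\gamma$. Set
$$\mu=\frac1{1200\gamma_1\gamma_2},\quad\varepsilon=\frac{\mu}{10\gamma_0},\quad q=\frac\varepsilon\gamma,\quad\eta=\frac q{10},\quad\theta=\frac{q\eta}{150\gamma_0\gamma_2}.$$

**Weights and Lengths.** Each edge is *open* or *contracted*. An open edge has a weight $z_e$, a length $\ell_e$ and gradient $\nabla_e=c_e-\ell_e$. A contracted edge has length $m^{-15}$ and gradient $c_e$. Initially, all edges are open with $z_e=\ell_e=1$.

We keep two cycle solvers with threshold $\eta$. The *descent solver* uses these gradients, quality $q$ and $\Gamma=\eta$. The *push solver* uses zero gradients, quality $1$ and $\Gamma=\theta$. All flow applied by either solver is added to $z$.

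After each step, we read $z_e$ for every reported open edge. If $|\ell_ez_e-1|>\eta$, we make a *length change*:

- If $z_e\ge m^2$, contract $e$.
- Otherwise, raise $z_e$ to $1$ if it is below $1/2$, and then set $\ell_e=1/z_e$.

In any case, we update $e$ in both solvers. Between steps, open edges therefore satisfy $|\ell_ez_e-1|\le3\eta$ and $m^{-2}\le\ell_e\le2$. In particular, $\|d\|\le2\|d\|_1$ for all $d$.

**Sending Flow.** Given $\rho\ge\operatorname{dist}(u,v)$, the step `Send`$(u,v,\rho)$ moves $\theta/\rho$ units from $u$ to $v$. It repeats the following $\gamma_0$ times. Let $f$ be the amount not yet sent. Insert an edge $(v,u)$ of length $\rho'=\theta/f\ge\rho$ and gradient $-2\gamma\rho'$ into the push solver, call `ApplyCycle`, read the flow on this edge and delete it.

The new edge closes a cycle of ratio at most $-\gamma$, so the call succeeds. It moves between $f/(2\gamma)$ and $f$ units. We stop early once all but an $m^{-20}$ fraction has been sent, which happens within $\gamma_0$ repetitions. The resulting flow has length at most $\gamma_0\theta\le\eta$.

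**Batches.** A *block* is a connected component of the contracted edges that does not contain $g$. It is *heavy* if $a(B)\ge m^{-15}A$. Its *root* is the zero of $b_B$.

`Probe` works in batches and maintains an interval $I$, initially $\mathbb R$. At the start of a batch, let $\lambda_0$ be the point of $I$ closest to the median root of the heavy blocks, and let $F=\max_B|b_B(\lambda_0)|$. A block is *active* if $|b_B(\lambda_0)|\ge m^{-13}F$. Let $k$ and $h$ be the numbers of active and heavy blocks.

Within the batch, we write $\lambda=\lambda_0+\xi F/A$ with $|\xi|\le m$. Fix a representative in each block. Let $D(\xi)$ be the vector with entry $b_B(\lambda)/F$ at the representative of $B$. Thus $D(\xi)=D(0)+\xi\hat a$, where $\hat a$ has entries $a(B)/A$.

The algorithm uses a sparse version $d(\xi)=d^0+\xi a^0$. Here $d^0$ is $D(0)$ restricted to active blocks and rounded to multiples of $m^{-13}$. Likewise, $a^0$ is $\hat a$ restricted to heavy blocks and rounded to multiples of $m^{-15}$. Then $\|d(\xi)-D(\xi)\|_1\le2m^{-12}$.

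A batch has up to two *phases*. Phase 1 fixes $\xi=0$ and has size $k'=k$. Phase 2 lets $\xi$ range over the multiples of $m^{-13}$ in $[-m,m]$ and has size $k'=k+h$, capped at $m$.

**Routings.** A *link* $(u,v,f,\rho)$ carries $f>0$ units from $u$ to $v$, where $\rho\ge\operatorname{dist}(u,v)$. We maintain links that together route $d(\xi)$. Their length $L=\sum f\rho$ is at least $\|d(\xi)\|$.

The links are stored in levels $0,\dots,J$, in the manner of [BS80]. Level $j$ has its own sparsifier $H_j$, and its links are edges of $H_j$. A link *breaks*, and is discarded, when its edge is deleted or changed.

To *rebuild* level $j$, discard all links of levels $j,\dots,J$. Take the part of $d(\xi)$ that the remaining links do not route. Make its support and $g$ the terminals of $H_j$, and route it optimally in $H_j$. This also counts as a rebuild of the levels above $j$, which are left empty. When level $0$ is rebuilt in Phase 2, we first choose $\xi$ to minimize the routing length in $H_0$. This length is convex in $\xi$, so binary search suffices.

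Let $T_j=\lceil k'/K^j\rceil$, so that $T_J=1$. `Reroute` tosses a coin with success probability $1/T_j$ for each level. A level is *due* if its coin succeeds or if more than $T_j$ links have broken since its last rebuild. `Reroute` rebuilds the lowest level that is due. The first call in a phase rebuilds level $0$.

**Algorithm Description.** Fix a probability vector $p$ with $O(\log m)$-bit entries and $\sum_v|p_v-a_v/A|\le m^{-12}$. The *drift* is $\sum_vp_v|\ell_{(g,v)}-\frac12|$.

```
Probe:
  loop                                    // one batch per iteration
    compute λ0 and F, and record the pair; if F = 0, stop
    Phase 1: perform Round up to h times  // no limit if A = 0
    Phase 2: if the batch has not ended, perform Round until it does
    update the blocks
    I ← [λ − 2m^(-4) F/A, λ + 2m^(-4) F/A], where λ = λ0 + ξF/A

Round:
  loop
    descent: call ApplyCycle on the descent solver until it certifies
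    if the drift is at most 4μ, leave the loop
    centering: sample v from p
      if ℓ(g,v) < 1/2 then Send(v,g,2) else Send(g,v,2)
  Reroute
  if L ≤ m^(-7), end the batch
  else push: sample a link (u,v,f,ρ) with probability fρ/L; Send(u,v,ρ)
```

`Probe` is cut off after $m^{1+o(1)}$ operations (see Theorem 13), or if $A>0$ and no heavy block exists. Its *candidates* are the numbers $\lambda_0+i\,m^{-12}F/A$, over all recorded pairs and all integers $|i|\le m^{13}+1$.

**Implementation Details.** The roots of the heavy blocks are kept in a search tree. The points $(a(B),w(B))$ are kept in a dynamic convex hull [OvL81], which yields $F$ and each active block in polylogarithmic time.

Rounding takes $O(\log m)$ comparisons per entry, so the data structures never see an input number. As in [CKL+24], they work with polylogarithmic precision, and we ignore these rounding errors. Each $\lambda_0$ is either a root or an affine function of the previous $\lambda_0$ with coefficients of polynomial length. Hence all numbers have polynomial length.

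## 5 Proof of Correctness and Runtime

### 5.1 Overview

We analyze `Probe` against a fixed *target* $y^*$, which it does not know. As long as the batch scale $F$ is too coarse to distinguish the good pivots from each other, $y^*$ is almost optimal, and nearly all of the slope sits at $y^*_v=1/2$.

The centering steps force the current vertex potentials to share the second property. An error in $\lambda$ then has almost no effect on the expected gain of a push, so $\lambda$ can be chosen simply to shorten the routing. Once the scale becomes too fine, the analysis ends, but by then a good pivot is among the candidates.

We call a quantity *negligible*, and write $\mathrm{negl}$, if it is $O(m^{-11})$.

### 5.2 Splitting and the Target

**Lemma 4.** *Given $S=S_\lambda$ and $S^\circ=S^\circ_\lambda$, let $S'$ consist of the vertices of $S$ that cannot reach a vertex of positive slope in $S\setminus S^\circ$. Then $a(S')=a(S^\circ)$, and*
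$$\beta=\min(\beta_{G[S']},\lambda)\text{ on }S',\qquad\beta=\lambda\text{ on }S\setminus S',\qquad\beta=\max(\beta_{G[V\setminus S]},\lambda)\text{ on }V\setminus S.$$

*Proof.* The set $S'$ is closed, contains $S^\circ$, and has no other vertex of positive slope.

Let $\lambda'<\lambda$ and $Y=S_{\lambda'}\setminus S^\circ$. Comparing $S_{\lambda'}$ with $S_{\lambda'}\cap S^\circ$ gives $b_Y(\lambda')\ge0$. Comparing $S^\circ$ with $S^\circ\cup S_{\lambda'}$ gives $b_Y(\lambda)\le0$. Thus $a(Y)=0$. Since $S_{\lambda'}$ is closed and contained in $S$, it lies in $S'$. It is therefore the largest optimal set of $G[S']$.

For $\lambda'>\lambda$ we have $S_{\lambda'}\supseteq S$, so $S_{\lambda'}\setminus S$ is the largest optimal set of $G[V\setminus S]$. ∎

For $A>0$, let $\lambda^-$ be the smallest value with $a(S_\lambda)\ge\mu A$, and let $\lambda^+$ be the smallest value with $a(S_\lambda)>(1-\mu)A$. Define
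$$S^-=S^\circ_{\lambda^-},\qquad S^+=S_{\lambda^+},\qquad X=S^+\setminus S^-,\qquad\Delta=(\lambda^+-\lambda^-)A.$$
Let $\lambda^*$ be the root of $b_X$. For $A=0$, let $S^-$ and $S^+$ be the smallest and largest optimal sets, and let $\Delta=0$. The target is $y^*=\frac12(\mathbf1_{S^-}+\mathbf1_{S^+})$. Its slacks $s^*_e$ lie in $\{0,\frac12,1\}$.

**Lemma 5.** *We have $a(X)\ge(1-2\mu)A$. The interval $[\lambda^-,\lambda^+]$ contains $\lambda^*$ and consists of good pivots. The value $\langle b(\lambda^*),y^*\rangle$ is within $\Delta$ of the optimal weight at $\lambda^*$.*

*Proof.* The derivatives of the optimal weight give $a(S^-)<\mu A$ and show that every point of the interval is a good pivot. The optimality of $S^-$ and $S^+$ gives $b_X(\lambda^-)\le0\le b_X(\lambda^+)$, so $\lambda^*$ lies in the interval.

Moving from $\lambda^-$ to $\lambda^*$ changes the difference between the weights of any two sets by at most $\Delta$. So $S^-$ is within $\Delta$ of optimal at $\lambda^*$, where $S^+$ has the same weight. ∎

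A contraction of $e$ is *correct* if $s^*_e=0$. A batch is *valid* if $\Delta\le m^{-12}F$. We analyze `Probe` without its cutoff, up to the time $\tau$ at which one of the following first happens:

- it stops with $F=0$;
- it records a batch that is not valid;
- it is about to make an incorrect contraction.

All statements below refer to this period. During it, $y^*$ is constant on each block and integral on the component of $g$. So $X$ is a union of blocks, and a heavy block exists if $A>0$.

### 5.3 Batches

In a given batch, let $\xi^*$ correspond to $\lambda^*$, and let $D^*=D(\xi^*)$. The batch is *near* if $|\xi^*|\le m^{-14}$, and *far* otherwise. For $A=0$, all batches are near.

**Lemma 6.** *In every batch, $\lambda^*\in I$ and $|\xi^*|\le m$. The sum of $k$ over all batches, plus the sum of $h$ over all far batches, is $O(m\log m)$.*

*Proof.* If $|b_B(\lambda)|\le F'$ for all blocks, then
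$$|\lambda-\lambda^*|=|b_X(\lambda)|/a(X)\le mF'/A.\tag{2}$$
In particular, $|\xi^*|\le m$.

When a batch ends, $d(\xi)$ has a flow of length at most $m^{-7}$. Every edge with exactly one endpoint in a given new block is open and has length at least $m^{-2}$. Hence $|b_B(\lambda)|\le2m^{-5}F$ for all new blocks. By (2), the new interval contains $\lambda^*$. On this interval all block weights are at most $F/2$ in absolute value, so $F$ at least halves from batch to batch.

Call a block *doomed* in a batch if $|b_B(\lambda^*)|\ge m^{-29}F$. Every block satisfies $|b_B(\lambda^*)|\le(m+1)F$, so it is doomed in $O(\log m)$ batches at most. At most $2|V|$ blocks ever exist.

In a near batch, all active blocks are doomed. In a far batch, this holds for the active blocks that are not heavy, since their weights at $\lambda_0$ and $\lambda^*$ differ by at most $m^{-14}F$. Moreover, because $\lambda^*\in I$, the point $\lambda_0$ lies between $\lambda^*$ and the roots of at least half of the heavy blocks. Each of these has $|b_B(\lambda^*)|\ge a(B)|\lambda_0-\lambda^*|\ge m^{-29}F$ and is doomed. ∎

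Since $k\ge1$, there are $O(m\log m)$ batches.

### 5.4 The Potential

Define
$$\Psi=\sum_{e\text{ open}}\Big(z_es^*_e+\ln\frac{2m^2}{z_e}\Big).$$
Every term is nonnegative, and initially $\Psi=O(m\log m)$. A contraction removes a term. Raising $z_e$ to $1$ decreases its term, because $s_e^*\le1$. So length changes never increase $\Psi$.

Call a state *balanced* if the descent solver has just issued its certificate. By linear programming duality, there is then a vector $y$ with $|\nabla_e+y_v-y_u|\le\varepsilon\ell_e$ for all $e=(u,v)$. Equivalently,
$$|s_e(y)-\ell_e|\le\varepsilon\ell_e\ \text{ for open }e,\qquad|s_e(y)|\le\varepsilon\ell_e\ \text{ for contracted }e.\tag{3}$$
In particular, $|y_v-\ell_{(g,v)}|\le2\varepsilon$. Also, $y$ varies negligibly within a block.

**Lemma 7.** *A successful descent call decreases $\Psi$ by at least $q\eta/2$. In a balanced state, adding a flow $x$ that routes $d$ and has $\|x\|_\ell\le\eta$ increases $\Psi$ by at most $-\langle d,y^*-y\rangle+2\varepsilon\|x\|_\ell$.*

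*Proof.* Let $\|x\|_\ell\le\eta$. For open edges, $|\ell_ez_e-1|\le3\eta$ gives
$$-\ln(1+x_e/z_e)\le-\ell_ex_e+5\eta\ell_e|x_e|.$$
Contracted edges have $s_e^*=0$. By (1), the increase of $\Psi$ is therefore at most
$$\langle\nabla,x\rangle-\langle d,y^*\rangle+5\eta\|x\|_\ell.$$
For a descent, $d=0$ and this is at most $-q\eta+5\eta^2=-q\eta/2$. In a balanced state, $\langle\nabla,x\rangle\le\langle d,y\rangle+\varepsilon\|x\|_\ell$, and $5\eta\le\varepsilon$. ∎

Let $\omega=\|D^*\|$, measured in the current lengths. The algorithm does not know this value.

**Lemma 8.** *In a balanced state, $\langle D^*,y^*-y\rangle\ge\omega/2-\mathrm{negl}$. If moreover $A>0$ and the drift is at most $4\mu$, then $|\langle\hat a,y^*-y\rangle|\le7\mu$ and*
$$|\xi-\xi^*|\le5\big(\|d(\xi)\|+\omega\big)+\mathrm{negl}\qquad\text{for all }|\xi|\le m.\tag{4}$$

*Proof.* Maximize $\langle D^*,\cdot\rangle$ over the face of $\{s\ge0\}$ on which all contracted edges have slack zero. This face contains $y^*$. On it, the objective equals $\langle b(\lambda^*),\cdot\rangle/F$ up to an additive constant. By Lemma 5 and validity, the maximum is at most $\langle D^*,y^*\rangle+m^{-12}$.

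By duality, the maximum equals $\langle c,x\rangle$ for a flow $x$ that routes $D^*$ and is nonnegative on open edges. We may take its support to be a forest, so that $|x_e|\le\|D^*\|_1\le2m$. Now (1) and (3) give
$$\langle D^*,y^*-y\rangle+m^{-12}\ \ge\ \sum_ex_es_e(y)\ \ge\ (1-\varepsilon)\|x\|_\ell-\mathrm{negl}.$$
Since $\|x\|_\ell\ge\omega$, the first claim follows.

By Lemma 5, $\sum_vp_v|y^*_v-\frac12|\le\mu+\mathrm{negl}$. The drift bound gives $\sum_vp_v|y_v-\frac12|\le5\mu$. Together they prove the second claim.

Along every edge $e$, the change in $y$ is within $2\ell_e$ of an integer. So $\operatorname{dist}(v,g)\ge\frac12(\frac12-|y_v-\frac12|)$. Since $\hat a\ge0$, and the component of $g$ has negligible diameter,
$$\|\hat a\|=\sum_v\hat a_v\operatorname{dist}(v,g)\ge\tfrac12(\tfrac12-5\mu)-\mathrm{negl}\ge\tfrac15.$$
The triangle inequality applied to $(\xi-\xi^*)\hat a=D(\xi)-D^*$ yields (4). ∎

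**Lemma 9.** *Conditioned on the past, a centering step decreases $\Psi$ by at least $\theta\mu$ in expectation. A push increases it by at most $\theta\,(37\mu-\omega/(4L))$ in expectation.*

*Proof.* Apply Lemma 7. The error term of one `Send` is at most $2\varepsilon\gamma_0\theta=\theta\mu/5$. The unsent amount is at most $m^{-20}\theta/\rho\le\theta m^{-5}$, so the total error is below $\theta\mu/4$.

A centering step routes $\frac\theta2\sigma_v\mathbf1_v$, where $\sigma_v=1$ if $\ell_{(g,v)}<\frac12$ and $\sigma_v=-1$ otherwise. The drift exceeds $4\mu$, so
$$\sum_vp_v\sigma_v(y_v^*-y_v)\ge4\mu-2\varepsilon-\mu-\mathrm{negl}\ge\tfrac52\mu.$$
This proves the first claim.

A push routes $(\theta/L)\,d(\xi)$ in expectation. By Lemma 8 and $L>m^{-7}$,
$$\langle d(\xi),y^*-y\rangle\ge\omega/2-7\mu|\xi-\xi^*|-\mathrm{negl}\ge\omega/2-35\mu(L+\omega)-\mathrm{negl}\ge\omega/4-36\mu L.\qquad∎$$

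Thus a push with any value of $\xi$ is nearly harmless. It makes progress whenever $L$ is comparable to $\omega$.

### 5.5 Keeping the Routing Short

Let $\bar\omega=\max(\omega,m^{-8})$. Let $R_j$ be the largest value that $\bar\omega$ had at the most recent rebuilds of levels $0,\dots,j$, and let $R_{-1}=0$. Rebuilding level $j$ sets $R_i=\max(R_{j-1},\bar\omega)$ for all $i\ge j$.

All rounds in Phase 1 of a far batch are called *stale*. Any other round is *fresh* if it is the first of its phase or if $R_J\le2^{J+1}\bar\omega$ just before `Reroute`. Otherwise it is stale.

**Lemma 10.** *A push in a fresh round has $L\le\gamma_1\omega$, where $\gamma_1=\gamma^{O(J)}$.*

*Proof.* Let $L_j$ be the length of level $j$ at its last rebuild. When level $0$ is rebuilt, some admissible $\xi$ is negligibly close to $\xi^*$. In Phase 1 this is because the batch is near. Hence $L_0\le2\gamma R_0$.

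By (4), the chosen value satisfies $|\xi-\xi^*|\le20\gamma R_0$, and it is kept until level $0$ is rebuilt again. So at a rebuild of level $j\ge1$,
$$\|d(\xi)\|\le\omega+2|\xi-\xi^*|+\mathrm{negl}\le42\gamma R_j.$$
The demand passed to level $j$ differs from $d(\xi)$ by the intact links of the lower levels. Therefore
$$L_j\le\gamma\Big(42\gamma R_j+\sum_{i<j}L_i\Big).$$
By induction, $L\le\gamma^{O(J)}R_J$.

In a fresh round, $R_J\le2^{J+1}\bar\omega$ also holds after `Reroute`. This gives $L\le\gamma_1\bar\omega$. A push requires $L>m^{-7}$, which forces $\bar\omega=\omega$. ∎

Truncate the process after an arbitrary fixed number of steps, so that all expectations are finite. Let $N_d$, $N_c$, $N_f$, $N_s$ and $N_\ell$ be the expected numbers of successful descents, centering steps, fresh pushes, stale pushes and length changes.

**Lemma 11.** *We have $N_s\le\gamma_2(m+N_f+N_\ell)$, where $\gamma_2=\gamma^{O(J)}$.*

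*Proof.* Consider any phase other than Phase 1 of a far batch. Each $\log_2(m^8R_j)$ lies in $[0,\Lambda]$ for $\Lambda=10\log_2m$. Let $W=4(J+1)\Lambda$ and
$$Q=\sum_{j=0}^JW^jT_j\log_2(m^8R_j).$$
After the first round, $0\le Q\le W^{J+1}k'$.

A rebuild of level $j$ caused by broken links raises $Q$ by at most $W^{J+1}T_j$. We charge this to the more than $T_j$ links that broke. Each break is charged at most $J+1$ times.

Coins cause a rebuild of some level $i'\le i$ with probability at most $(J+1)/T_i$. So they raise the $i$-th term of $Q$ by at most $(J+1)\Lambda W^i$ in expectation. In a fresh round, the total is at most $W^{J+1}$.

In a stale round, $R_J>2^{J+1}\bar\omega$, so some $j$ satisfies $R_j>2\max(R_{j-1},\bar\omega)$. No term with index at least $j$ can increase. With probability at least $1/T_j$, a level at or below $j$ is rebuilt, and then $R_j$ halves. Apart from the charged amounts, the expected change of $Q$ is therefore at most
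$$-W^j+(J+1)\Lambda\sum_{i<j}W^i\le-\tfrac12.$$

Hence the expected number of stale rounds in these phases is at most $\gamma^{O(J)}$ times the expected sum of their sizes $k'$, their fresh rounds and their breaks. By Theorem 3, a length change breaks $O(J\gamma)$ links. Each batch has only one round without a push.

Apply this bound first to Phase 1 of the near batches, whose sizes sum to $O(m\log m)$ by Lemma 6. The same lemma bounds the number of rounds in Phase 1 of the far batches by $O(m\log m)$. Then apply the bound to Phase 2. Its size is at most $k+h$, and it starts only after $h$ rounds of Phase 1, which we have just bounded. ∎

### 5.6 Correctness

**Lemma 12.** *The expected time spent up to $\tau$ is $m^{1+o(1)}$. The probability that $\tau$ is caused by an incorrect contraction is $o(1)$.*

*Proof.* Let $\Psi_0$ be the initial potential and $\Psi_1\ge0$ the final one. Lemmas 7, 9 and 10 give
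$$\mathbb E\Psi_1\le\Psi_0-\frac{q\eta}2N_d-\theta\mu N_c-\frac{\theta}{4\gamma_1}N_f+37\theta\mu\,(N_f+N_s).\tag{5}$$
Each length change requires flow of length at least $\eta$ on its edge. So
$$N_\ell\le N_d+\frac{\gamma_0\theta}{\eta}(N_c+N_f+N_s).$$
Since $\gamma_2\gamma_0\theta/\eta\le1/150$, Lemma 11 yields
$$N_f+N_s\le4\gamma_2(m+N_f+N_d)+N_c/75.$$
Substitute this into (5), and use $148\mu\gamma_2\le1/(8\gamma_1)$ and $\theta\le q\eta$:
$$\mathbb E\Psi_1+\frac{q\eta}4N_d+\frac{\theta\mu}2N_c+\frac\theta{8\gamma_1}N_f\le\Psi_0+m.$$
All five counts are therefore $m^{1+o(1)}$, and $\mathbb E\Psi_1=O(m\log m)$. These bounds do not depend on the truncation. An incorrect contraction requires $\Psi_1\ge m^2/2$, so Markov's inequality gives the second claim.

Each step and each length change takes amortized time $m^{o(1)}$. It remains to bound the rebuilds. Suppose `Reroute` rebuilds level $j\ge1$. The demand to be routed is a sum of links that broke since level $j-1$ was last rebuilt. That level is not due, so there are at most $T_{j-1}\le KT_j$ such links.

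Every rebuild of a level $j$ thus takes time $T_jm^{o(1)}$, if we charge the removal of links and terminals to their creation. This amounts to $m^{o(1)}$ in expectation per round, per break and per unit of phase size. The phase sizes were bounded in the proof of Lemma 11. ∎

**Theorem 13.** *With a suitable cutoff of $m^{1+o(1)}$ operations, the following holds with probability at least $3/4$. If $A>0$, some candidate of `Probe` is a good pivot. If $A=0$, its contracted edges determine the smallest and the largest optimal set in linear time.*

*Proof.* Set the cutoff to ten times the bound of Lemma 12. With probability at least $3/4$, the time $\tau$ is reached before the cutoff and all contractions up to then are correct.

Let $A>0$. If `Probe` stops with $F=0$, then $\lambda_0=\lambda^*$ by (2). Otherwise it has recorded a batch with $\Delta>m^{-12}F$. The interval $[\lambda^-,\lambda^+]$ contains $\lambda^*$ and is longer than the spacing $m^{-12}F/A$ of this batch's candidates. By (2), these candidates extend to both sides of $\lambda^*$. So one of them lies in the interval and is good by Lemma 5.

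Let $A=0$. Then every batch is valid, so `Probe` stops with all blocks having weight zero. Consider the closed sets whose indicator vectors have slack zero on all contracted edges. They agree on the component of $g$, where their values follow by a search from $g$. They are otherwise unions of blocks, so they all have the same weight.

The sets $S^-$ and $S^+$ are among them, and hence are the smallest and the largest. Make the contracted edges of $G$ bidirectional. Then $S^-$ consists of the vertices reachable from a vertex fixed to $1$, and $S^+$ of those that cannot reach a vertex fixed to $0$. ∎

### 5.7 Runtime

*Proof of Theorem 1.* Let $M$ be the size of the original input.

For a fixed $\lambda$, run the static version of `Probe` $O(\log M)$ times on the weights $b(\lambda)$. Among the closed sets of maximum weight that it returns, take the smallest and the largest. With high probability, these are $S^\circ_\lambda$ and $S_\lambda$. This tests whether $\lambda$ is a good pivot. If it is not, the violated inequality shows on which side all good pivots lie.

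To find a good pivot, run `Probe` on the parametric instance. Its candidates form $m^{1+o(1)}$ arithmetic progressions with $m^{O(1)}$ members in total. Test the median of their medians, weighted by their sizes. Each unsuccessful test eliminates a constant fraction of the candidates, so $O(\log m)$ tests suffice. Repeating the whole search $O(\log M)$ times finds a good pivot with high probability.

By Lemma 4, it remains to solve $G[S']$ and $G[V\setminus S]$. These are vertex-disjoint, and each has total slope at most $(1-\mu)A$. If $A=0$, one static computation gives $\beta=-\infty$ on the largest optimal set and $\beta=\infty$ elsewhere.

Each level of the recursion takes time $M^{1+o(1)}$. The total slope of a subinstance is within a factor $M$ of its largest slope. So it is zero or lies in one of $\kappa$ intervals of ratio $2M$. As it shrinks by a factor $1-M^{-o(1)}$ per level, the depth is $(\kappa+1)M^{o(1)}$. There are polynomially many subinstances, and a union bound completes the proof. ∎

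## 6 Conclusion

All breakpoints of an MPMC instance with affine real capacities can be found in almost-linear time per slope scale, independently of all other numbers in the input. The result is theoretical: it inherits the large subpolynomial factors of the underlying data structures, and we have not implemented it.

**Open Questions.** The main question is whether the factor $\kappa$ can be removed. It would suffice to find pivots that balance the number of vertices rather than the slope, but our centering argument depends on the slope weighting. It would also be interesting to derandomize the pushes, and to find the breakpoints in a single ascending sweep, as in [BKM+24], within the same bound.
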